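\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bbm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
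\newcommand{\cX}{\mathcal X}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Global solutions for water waves with emerging bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bounded mass of ideal fluid lying on a plane collapses under its own weight, and its shoreline advances over dry ground. We prove that the three-dimensional free surface Euler equations describing this motion, without surface tension, have global classical solutions for an open set of shallow irrotational data. This set contains every flat enough spherical cap released from rest, and shallow mounds of arbitrary shape given enough outward velocity. The contact angle decays like $t^{-3}$, the rescaled surface converges, and the Saint-Venant approximation holds uniformly up to $t=\infty$.
\end{abstract}

\section{Introduction}

Consider a bounded mass of incompressible inviscid fluid lying on the plane $\{x_3=0\}$ of $\R^3=\{(x,x_3)\}$. At time $t$ it fills a domain $\mathcal D_t$, bounded by the wet part of the plane and by a free surface. These two faces meet along a closed curve, the water line. The velocity $v$ and the pressure $p$ obey
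\begin{equation}\tag{E}\label{E}
\p_tv+v\cdot\nabla v=-\nabla p-ge_3,\qquad \dive v=0,\qquad \curl v=0\qquad\text{in }\mathcal D_t,
\end{equation}
\begin{equation}\tag{BC}\label{BC}
\mathcal D_t\text{ is transported by }v,\qquad v_3=0\text{ on the plane},\qquad p=0\text{ on the free surface}.
\end{equation}
The collapse of such a mass was studied by Penney and Thornhill and, experimentally, by Martin and Moyce \cite{PT,MM}. We ask whether the flow can remain regular for all time.

Without a water line, local existence in Sobolev spaces is due to Wu \cite{Wu97,Wu99}, and small localized waves on an infinite ocean exist globally because they disperse \cite{Wu11,GMS,IP,AD}. Much less is known when the bottom emerges. Vertical plane walls can be removed by reflection \cite{ABZ}. For a general bottom and small contact angles, de Poyferr\'e \cite{dP} obtained short time a priori estimates; weighted estimates are given by Ming \cite{Ming}. With surface tension and friction at the contact points, local well-posedness in two dimensions was proved by Ming and Wang \cite{MW}, and recently extended to compressible liquids \cite{HLW}. Lannes and M\'etivier \cite{LMe} solved the shoreline problem locally for one-dimensional shallow water models. Global results are available for viscous fluids near equilibrium \cite{GT}. Apart from the case of reflection, we know of no global existence theorem for the Euler equations with a moving water line.

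We call \emph{profile} a pair $(\rho,\varphi)$ of smooth functions on the closure of a smooth, bounded, simply connected domain $B_0\subset\R^2$, with $\rho>0$ in $B_0$ and $\rho=0$, $\nabla\rho\ne0$ on $\p B_0$. A profile and an aspect ratio $\eps_0>0$ define the data
\begin{equation}\label{data}
\mathcal D_0=\{x\in B_0,\ 0<x_3<\eps_0\rho(x)\},\qquad v(0)=\nabla\phi,
\end{equation}
where $\phi$ is harmonic, equals $\varphi$ on the free surface, and has zero normal derivative on the plane. We choose the unit of time so that $g=1/\eps_0$. The formal limit $\eps_0\to0$ is then the Saint-Venant system
\begin{equation}\tag{SV}\label{SV}
\p_th+\dive(hu)=0,\qquad \p_tu+u\cdot\nabla u+\nabla h=0\qquad\text{in }\{h>0\}.
\end{equation}
We call a flow \emph{regular} on an interval $I$ if it is smooth on $I\times\overline{B_0}$ and is an embedding of $\overline{B_0}$ at each time.

\begin{defn}
A profile is \emph{spreading} if \eqref{SV} has a global solution with data $(\rho,\nabla\varphi)$ whose flow is of the form $(1+t)Y(\frac t{1+t},\cdot)$, with $Y$ regular on $[0,1]$.
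\end{defn}

We say that $(\rho,\varphi)$ is $\delta$-close to $(\rho_*,\varphi_*)$ in $C^K$ if, for some diffeomorphism $\Psi$ between their domains, $\Psi-\mathrm{id}$, $\rho\circ\Psi-\rho_*$ and $\varphi\circ\Psi-\varphi_*$ have $C^K$ norms at most $\delta$. We then identify $\{0<z<\rho_*\}$ with $\Omega_0=\{0<z<\rho\}$ through $(y,z)\mapsto(\Psi(y),z\rho(\Psi(y))/\rho_*(y))$.

\begin{thm}\label{main}
There is an integer $K$ with the following property. Let $(\rho_*,\varphi_*)$ be a spreading profile, with rescaled flow $Y_*$. There exist $\delta,C>0$ such that, if $0<\eps_0\le\delta$ and $(\rho,\varphi)$ is $\delta$-close to $(\rho_*,\varphi_*)$ in $C^K$, then \eqref{E}, \eqref{BC}, \eqref{data} has a classical solution for all $t\ge0$. It is unique in the class of Definition~\ref{class}, and it has the following properties, where $\tau=t/(1+t)$.
\begin{enumerate}
\item The particle starting from $(y,\eps_0z)$ is at time $t$ at the point
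\[
\big((1+t)\,Y(\tau,y,z),\ \eps_0(1+t)^{-2}Z(\tau,y,z)\big),
\]
where $\eta=(Y,Z)\in C^{300}([0,1]\times\overline{\Omega_0})$. For every $\tau\in[0,1]$, $\eta(\tau)$ is a diffeomorphism onto a domain $\{0<z<h(\tau,y)\}$. In particular the rescaled surface has a limit as $t\to\infty$.
\item The contact angle lies between $C^{-1}\eps_0(1+t)^{-3}$ and $C\eps_0(1+t)^{-3}$, and $|\nabla v|\le C(1+t)^{-1}$. The Taylor coefficient, that is the inward normal derivative of $p$ on the free surface, equals $g\,(1+O(\eps_0^2(1+t)^{-4}))$.
\item As $\eps_0\to0$ and $(\rho,\varphi)\to(\rho_*,\varphi_*)$ in $C^K$, $\eta$ tends to $\eta_*=(Y_*,z/\det\nabla Y_*)$ in $C^{300}([0,1]\times\overline{\Omega_0})$.
\end{enumerate}
\end{thm}

\begin{cor}\label{examples}
The theorem applies to the following profiles:
\begin{enumerate}
\item $(1-x\cdot Qx,\ \frac12x\cdot Lx)$, for any positive definite $Q$ and any symmetric $L$;
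\item $(\lambda^{-2}\rho,\ \frac12|x|^2+\lambda^{-1}\varphi)$, for any profile $(\rho,\varphi)$ and all large $\lambda$.
\end{enumerate}
In particular, a spherical cap with small enough contact angle, released from rest, generates a global solution.
\end{cor}

The hypothesis of the theorem bears only on the two-dimensional system \eqref{SV}. The solution need not be close to an explicit one, and in the first family the fluid may begin by contracting. The theorem also holds on an inclined plane, because a uniformly accelerated frame removes the tangential part of gravity. Item 3 may be compared with the shallow water limit for finite times and positive depth \cite{AL}. We do not treat vorticity, curved bottoms or two-dimensional fluids, and our value of $K$ is very large.

The proof starts from a projective change of variables that sends $t=\infty$ to $\tau=1$. It preserves \eqref{SV}, and turns \eqref{E} into a system whose aspect ratio $\eps=\eps_0(1-\tau)^3$ vanishes at the final time. This degeneracy is the main difficulty. With frozen coefficients, the squared frequency of a wave is $\eps^{-1}|\xi|\tanh(\eps h|\xi|)$, so that norms with many time derivatives should be expected to blow up. We use two bounds on the vertical kinetic energy. The first says that it is essentially at most half of the kinetic energy, which limits the growth at the highest order to $\eps^{-1/2}$ per derivative. The second says that it is negligible as long as a derivative costs less than $\eps^{-1}$. The gap between these exponents leaves room for a hierarchy of growth rates in which the low norms are integrable in time.

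Section~\ref{geom} contains the change of variables. Section~\ref{analysis} proves elliptic estimates which are uniform as the contact angle tends to zero. The equations are differentiated in Section~\ref{quasi}, and the global a priori bound is Proposition~\ref{apriori} in Section~\ref{energy}. Section~\ref{construction} constructs the solutions and proves the theorem.

Several ideas come from earlier work. From \cite{dP} we take the use of material derivatives and the regularity theory at a small angle. The form of the energy and the use of Lie derivatives go back to Christodoulou and Lindblad \cite{CL,Li}. Trading two time derivatives for one space derivative is the method of Coutand and Shkoller \cite{CS} for a gas in vacuum. Serre \cite{Se} used the projective transformation to obtain global gas flows. Global expanding gases with a free boundary were constructed in \cite{Si,HJ,SS,PHJ}, and these are the closest analogues of our theorem. Letting high norms grow while low norms stay under control is a familiar device near Big Bang singularities, see \cite{FRS}. The iteration on a time-differentiated equation is in the spirit of Dafermos and Hrusa \cite{DH}.

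\section{Geometry of the problem}\label{geom}

\subsection{Compactification of time}
Set
\begin{equation}\label{change}
s=\frac1{1+t},\quad \tau=1-s,\quad \eps=\eps_0s^3,\quad \mu=\eps^2,\quad x=\frac ys,\quad x_3=\frac{\eps z}s,\quad p=s^2P.
\end{equation}
In the variables $(y,z)$ the fluid fills a domain $\Omega_\tau$, with free surface $S$ and bottom $B$. Its flow $\eta(\tau):\Omega_0\to\Omega_\tau$ preserves volume. From now on $\nabla$, $\Delta$ and the scalar $\curl$ act on $y$, and $\p=(\nabla,\p_z)$. Let $D$ be the material derivative with respect to $\tau$, and define on $\Omega_\tau$
\[
\eta_j=(Y_j,Z_j)=D^j(y,z),\qquad\text{so that}\quad \eta_j\circ\eta=\p_\tau^j\eta .
\]
All the $Z_j$ vanish on $B$. Since $\frac{d^2}{dt^2}(f/s)=s^3\frac{d^2f}{d\tau^2}$, the equations become
\begin{gather}
\dive\eta_1=0,\qquad \curl Y_1=0,\qquad \p_zY_1=\mu\nabla Z_1,\label{kin}\\
\ba:=(Y_2,a)=-\p P,\qquad a:=1+\eps D^2(\eps z),\qquad P|_S=0.\label{dyn}
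\end{gather}
If $S$ is the graph of $h$, we put $n=(-\nabla h,1)$. Then $\ba=an$ on $S$.

For $0\le i\le6$, the symbol $\mu_i$ stands for any constant multiple of $\eps_0^2s^{6-i}=\eps^2s^{-i}$. As $\mu$ is a polynomial in $\tau$, no other powers of $s$ will occur. Write $\ba_j=D^j\ba=(Y_{j+2},a_j)$. For $j\geq1$,
\begin{equation}\label{aj}
a_j=\mu Z_{j+2}+(j+1)\mu'Z_{j+1}+\sum_{2\le i\le\min(6,j+2)}\mu_iZ_{j+2-i},\qquad \mu'=-\frac{6\mu}s,
\end{equation}
and for $j=0$ this formula gives $a-1$.

\subsection{The limit system}
For $\eps_0=0$, equations \eqref{kin} and \eqref{dyn} say that $Y_1$ is independent of $z$ and that $P=h-z$. This is again \eqref{SV}. Hence $(\rho,\varphi)$ is spreading exactly when \eqref{SV}, with data $(\rho,\nabla\varphi-y)$, has a solution whose flow is regular on $[0,1]$.

We use two facts about \eqref{SV}, for data with $\nabla h\ne0$ on the boundary \cite[Theorems 1--4]{IT}. Smooth data generate a regular solution for a short time, and solutions that are $C^2$ up to the boundary are unique.

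\begin{proof}[Proof of Corollary~\ref{examples}]
The first family gives the classical affine flows $Y=A(\tau)y$, see \cite{Th,Si}, with
\[
A''=2A^{-T}Q/\det A,\qquad A(0)=I,\qquad A'(0)=L-I.
\]
The quantity $\frac12\operatorname{tr}(A'Q^{-1}A'^T)+2/\det A$ is conserved, so $A$ exists and is invertible for all $\tau$. For the second family, let $Y$ be the flow with data $(\rho,\nabla\varphi)$. The flow with data $(\lambda^{-2}\rho,\lambda^{-1}\nabla\varphi)$ is $Y(\tau/\lambda)$, which is regular on $[0,1]$ for large $\lambda$. Finally, a cap cut from a sphere of radius $R$ along a unit circle has the form \eqref{data} with $\eps_0=1/(2R)$, and $\rho\to1-|x|^2$ smoothly as $R\to\infty$.
\end{proof}

\subsection{Lagrangian identities}
We write $\xi\cdot d\xi'$ for the one-form $\sum_i\xi^id\xi'^i$. Differentiating $\ba\cdot d\eta_0=-dP$ in Lagrangian coordinates gives
\begin{equation}\label{mom}
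\sum_{b=0}^j\binom jb\ba_{j-b}\cdot d\eta_b=-dP_j,\qquad P_j=D^jP,\qquad P_j|_S=0.
\end{equation}
To differentiate the volume constraint, introduce the vector field
\[
[\xi,\xi',\xi'']=\sum_{i,j,k}\epsilon_{ijk}\,\xi^i\,\p\xi'^j\times\p\xi''^k .
\]
Its divergence is symmetric in the three arguments, and $[\xi,\eta_0,\eta_0]=2\xi$. It transforms as a vector field under volume preserving changes of coordinates. Hence the Lie derivative $\cL\xi=D\xi-(\xi\cdot\p)\eta_1$ acts on $[\eta_p,\eta_q,\eta_{q'}]$ by the Leibniz rule, raising one index at a time. For $j\geq 1$ let
\begin{equation}\label{Xi}
\Xi_j=\frac16\sum_{j_1+j_2+j_3=j}\frac{j!}{j_1!j_2!j_3!}\,[\eta_p,\eta_q,\eta_{q'}]=\eta_j+\cdots,
\end{equation}
where $p\ge q\ge q'$ is the decreasing rearrangement of $j_1,j_2,j_3$. In Lagrangian coordinates $\dive\Xi_j=\p_\tau^j\det\p\eta=0$. Each bracket is tangent to $B$, because the $\eta_j$ are horizontal there. The point of the rearrangement is that the highest time derivative carries no space derivative.

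We fix $r=300$, $N=10^{18}$ and $m=(N-24)/2$.

\begin{defn}\label{class}
A \emph{solution} on a compact interval $I\subset[0,1)$ is a family of embeddings $\eta(\tau)$ with $Z=0$ on the bottom, satisfying \eqref{kin}, \eqref{dyn}, with positive Taylor coefficient, such that
\[
\p_\tau^j\eta\in L^\infty(I;H^l(\Omega_0))\qquad\text{for }j+2l\le N,\ l\le m,
\]
and such that the normal component of $\eta_{N-1}$ is bounded in $L^2(S)$.
\end{defn}
The last trace exists by \eqref{timetrace} below.

\section{Analysis on thin domains}\label{analysis}

\subsection{Domains and norms}
An \emph{$M$-lens} is a domain $\Omega=\{y\in B,\ 0<z<h(y)\}$, where $B$ is a simply connected $C^2$ domain of diameter at most $M$, and
\[
h>0\text{ in }B,\qquad h=0\text{ on }\p B,\qquad\|h\|_{C^2(\overline B)}\le M,\qquad h+|\nabla h|\ge1/M .
\]
In this section $0<\eps\le1$ is a parameter, and constants do not depend on it. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $|\cdot|_S$ for that of $L^2(S,dy)$, and $|f|_{1/2}$ for the least $H^1(\Omega)$ norm of a function with trace $f$ on $S$.

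Lenses have a uniform cone property, so $H^2(\Omega)\subset L^\infty(\Omega)$ with a constant depending on $M$. The field $\Theta=(-\nabla h,z)/(h+|\nabla h|^2)$ is tangent to $B$, and $n\cdot\Theta=1$ on $S$. Integrating $\dive(f^2\Theta)$ gives
\begin{equation}\label{trace}
|f|_S^2\lesssim\|f\|\,\|f\|_{H^1}.
\end{equation}
On a moving domain, apply the same computation to $Df$ and integrate by parts in time. For any field $\Theta$ which is Lipschitz in space and time, tangent to $B$, and has $n\cdot\Theta\ge1$, we get
\begin{equation}\label{timetrace}
|Df|_S^2\le\frac d{d\tau}\,2\!\int_\Omega Df\,(\Theta\cdot\p)f+C\big(\|f\|_{H^1}^2+\|Df\|^2+\|D^2f\|^2\big).
\end{equation}
The vertical mean $\bar f(y)=\int_0^1f(y,\theta h(y))\,d\theta$ satisfies
\begin{equation}\label{mean}
\nabla\bar f=\overline{\nabla f}+\nabla h\ \overline{(z/h)\p_zf},\qquad \|(f-\bar f)/h\|+|f-\bar f|_S\lesssim\|\p_zf\|.
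\end{equation}

For a field $\xi=(u,w)$, with $u$ horizontal, set
\[
\|\xi\|_0^2=\|u\|^2+\eps^2\|w\|^2,\qquad \|\xi\|_l=\|u\|_{H^l}+\|\p_zw\|_{H^{l-1}}+\eps\|w\|_{H^l}\quad(l\ge1).
\]
If $w=0$ on $B$, integration in $z$ gives $\|w\|_{H^{l-1}}\lesssim\|\xi\|_l$. We put $\xi^\flat=u\cdot dy+\mu w\,dz$, and define the dual norm on one-forms by $\|\xi^\flat\|_0'=\|\xi\|_0$. Thus $\|F\|_0'\le\eps^{-1}\|F\|$.

\subsection{The div-curl problem}
For a horizontal vector $e$, let $\hat e=(e,e\cdot\nabla h)$. Denote by $\cB_l\xi$ the tensor on $S$ given by $(e_1,\dots,e_{l-1})\mapsto n\cdot\p^{l-1}\xi(\hat e_1,\dots,\hat e_{l-1})$. In particular $\cB_1\xi=n\cdot\xi$.

\begin{prop}\label{divcurl}
Let $l\ge1$, and let $\eps$ be small in terms of $M$ and $l$. Let $\xi=(u,w)\in H^l(\Omega)$ with $w|_B=0$, and put $c=\p_zu-\mu\nabla w$. Then, with a constant depending only on $M$ and $l$,
\[
\|\xi\|_l\lesssim\|\dive\xi\|_{H^{l-1}}+\|\curl u\|_{H^{l-1}}+\min\big(\eps^{-1}\|c\|_{H^{l-1}},\|c\|_{H^l}\big)+|\cB_l\xi|_{1/2}+\|\xi\|_{l-1}.
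\]
\end{prop}

\begin{proof}
It suffices to prove the estimate with $\eps^{-1}\|c\|_{H^{l-1}}$. The other version follows by applying this one to $\xi-(\int_0^zc\,dz,0)$.

\emph{First order.} Let
\begin{gather*}
\tn\xi^2=\|\xi\|_0^2+\|\nabla u\|^2+\|\p_zw\|^2+\eps^{-2}\|\p_zu\|^2+\eps^2\|\nabla w\|^2,\\
Q(\xi)=\det\nabla u+\p_zw\,\dive u-\p_zu\cdot\nabla w .
\end{gather*}
Expanding the squares,
\begin{equation}\label{gaffney}
\tn\xi^2=\|\xi\|_0^2+\|\dive\xi\|^2+\|\curl u\|^2+\eps^{-2}\|c\|^2-2\int_\Omega Q(\xi).
\end{equation}
Since $2Q(\xi)=\dive(\xi\dive\xi-(\xi\cdot\p)\xi)$, a field tangent to both faces satisfies
\[
2\int_\Omega Q(\xi)=-\int_S\nabla^2h(u,u)\,dy.
\]
This is classical for $H^1$ fields vanishing near the edge \cite[\S3.1.1]{Gr}. Such fields are dense among tangent $H^1$ fields, as one sees by truncating $|\xi|$ and using a logarithmic cutoff.

For a function $f$ on $S$, let $\langle f\rangle$ be the infimum of $\tn{\xi'}$ over the fields tangent to $B$ with $n\cdot\xi'=f$. Subtracting such a field from $\xi$ and using \eqref{trace}, we obtain for every $\xi$ tangent to $B$
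\begin{equation}\label{Q}
\Big|\int_\Omega Q(\xi)\Big|\lesssim\big(\|\xi\|_0+\langle n\cdot\xi\rangle\big)\tn\xi .
\end{equation}
For $f\in H^1(\Omega)$, the field $\bar f\,\Theta+(0,(f-\bar f)z/h)$ and \eqref{mean} show that
\begin{equation}\label{lift1}
\langle f\rangle\lesssim\|f\|_{H^1}.
\end{equation}
If $f$ vanishes where $h\le1/(4M)$, the field $(0,fz/h)$ gives the better bound
\begin{equation}\label{lift2}
\langle f\rangle\lesssim\|f\|+\|\p_zf\|+\eps\|f\|_{H^1}.
\end{equation}
The case $l=1$ follows from \eqref{gaffney}, \eqref{Q} and \eqref{lift1}.

\emph{Higher order.} Let $\cA=\sum_{|\alpha|<l}\tn{\p^\alpha\xi}$, and let $\cR$ be the sum of $\eps\cA$ and the right-hand side of the desired estimate. We show that $\cA\le\theta\cA+C_\theta\cR$ for every $\theta>0$. Choosing $\theta$ and then $\eps$ small will finish the proof.

The terms of $\cA$ with $|\alpha|\le l-2$ are $O(\cR)$. So are those in which $\p^\alpha$ contains $\p_z$, because
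\[
\|\p_zu\|_{H^{l-1}}+\eps\|\p_zw\|_{H^{l-1}}\lesssim\eps\cA,\qquad \p_z^2w=\p_z\dive\xi-\dive\p_zu,\qquad \p_z^2u=\p_zc+\mu\nabla\p_zw .
\]
It remains to treat $\nabla^{l-1}\xi$. Expand $\cB_l\xi$. The terms containing $\p_zu$ or $\p_z^2w$ are $O(\cR)$ in $H^1$. In those containing exactly one vertical derivative of $w$, substitute $\p_zw=\dive\xi-\dive u$. We find on $S$
\begin{equation}\label{bdry}
n\cdot\nabla^{l-1}\xi(e_1,\dots,e_{l-1})=\sum_i(e_i\cdot\nabla h)\,\nabla^{l-2}\dive u\big((e_j)_{j\ne i}\big)+f,\qquad\|f\|_{H^1}\lesssim\cR .
\end{equation}
Let $\chi$ be a smooth function of $h$, equal to $1$ for $h\le1/(4M)$ and to $0$ for $h\ge1/(2M)$. Each field considered below is a combination of components of $\nabla^{l-1}\xi$, taken as vector fields, with $C^1$ scalar coefficients depending only on $y$. For such a field the first four terms on the right of \eqref{gaffney} are $O(\cR^2)$.

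For $\xi'=(1-\chi)\nabla^{l-1}\xi$, \eqref{bdry}, \eqref{lift1} and \eqref{lift2} give $\langle n\cdot\xi'\rangle\lesssim\cR$. Hence $\tn{\xi'}^2\lesssim\cR^2+\cR\cA$.

Near the edge put $e=\nabla h/|\nabla h|$ and, for $0\le q<l$,
\[
\xi^q=(u^q,w^q)=\chi\,\nabla^{l-1}\xi(e,\dots,e,e^\perp,\dots,e^\perp),
\]
with $q$ copies of $e$. Let $\xi^{-1}=0$. Writing the divergence in the frame $(e,e^\perp)$ turns \eqref{bdry} into
\[
w^q-(q+1)\nabla h\cdot u^q=q|\nabla h|\,e^\perp\cdot u^{q-1}+f,\qquad \|f\|_{H^1}\lesssim\cR .
\]
So $\tilde\xi=(u^q,w^q/(q+1))$ satisfies $\langle n\cdot\tilde\xi\rangle\lesssim\cR+\tn{\xi^{q-1}}$. Moreover
\[
Q(\xi^q)=(q+1)Q(\tilde\xi)-q\det\nabla u^q,
\]
and for $q\geq1$ we have $(e^\perp\cdot\nabla)u^q=(e\cdot\nabla)u^{q-1}+O(|\nabla^{l-1}u|)$, which controls one column of the determinant. Thus \eqref{gaffney} and \eqref{Q} yield
\[
\tn{\xi^q}^2\lesssim\cR^2+\cA\,(\cR+\tn{\xi^{q-1}}).
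\]
By induction on $q$, $\tn{\xi^q}\le\theta\cA+C_\theta\cR$ for every $\theta>0$.
\end{proof}

\subsection{The vertical kinetic energy}
Let $\cH$ be the space of divergence free $L^2$ fields tangent to $B$, meaning that $\int\xi\cdot\p f=0$ for all $f\in H^1(\Omega)$ vanishing on $S$. Let $\cV\subset\cH$ consist of the fields whose flux $n\cdot\xi$ belongs to $L^2(S)$. Put
\[
\dist(\xi)=\inf\{\|\xi^\flat-d\psi\|_0':\ \psi\in H^1(\Omega)\}.
\]

\begin{lem}\label{vertical}
For $\xi=(u,w)$ in $\cH$ and in $\cV$ respectively,
\begin{align}
\eps\|w\|&\le(2^{-1/2}+C\eps)\|\xi\|_0+\dist(\xi),\label{v1}\\
\eps\|w\|&\le C\eps\big(|n\cdot\xi|_S+\|\xi\|_0\big)+\dist(\xi).\label{v2}
\end{align}
\end{lem}

\begin{proof}
Project $\xi$, orthogonally for $\|\cdot\|_0$, on the fields with $\xi^\flat$ exact. This moves $\xi$ by $\dist(\xi)$ and does not change $\int\xi\cdot\p f$ for any $f\in H^1$. So we may assume that $u=\nabla\psi$ and $\mu w=\p_z\psi$. By reflection, $\psi$ is smooth up to the open face $B$, and
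\[
\p_z(\mu w^2-|u|^2)+2\mu\dive(wu)=0 .
\]
Multiply by $(h-z-\theta)_+$ and integrate. The term on $B$ has a favorable sign, since $w=0$ there. As $\theta\to0$ we obtain
\[
\mu\|w\|^2-\|u\|^2\le2\mu\int_\Omega w\,u\cdot\nabla h\le M\eps\|\xi\|_0^2,
\]
which gives \eqref{v1}. Next, testing $\xi$ against $\psi-\bar\psi$,
\[
\mu\|w\|^2+\int_\Omega u\cdot(u-\nabla\bar\psi)=\int_S(n\cdot\xi)(\psi-\bar\psi)\,dy .
\]
By \eqref{mean}, $\|\nabla\bar\psi-\bar u\|+|\psi-\bar\psi|_S\lesssim\mu\|w\|$. As $\int u\cdot(u-\bar u)\ge0$, we conclude that $\|w\|\lesssim|n\cdot\xi|_S+\|u\|$.
\end{proof}

\subsection{Scalar problems}
We use the following qualitative result \cite{Da}, \cite[\S3.4]{dP}.

\begin{thm}\label{edge}
Let $l\geq1$. Consider a lens with smooth faces, whose angle is everywhere less than $\pi/(2l)$. Take a variational solution of the three-dimensional Poisson equation, with source in $H^{l-1}$, Neumann datum in $H^{l-1/2}(B)$, and either a Dirichlet datum in $H^{l+1/2}(S)$ or a Neumann datum in $H^{l-1/2}(S)$. Then it belongs to $H^{l+1}$.
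\end{thm}

After the substitution $z\mapsto\eps z$, this applies to $\p_z^2+\mu\Delta$ for small $\eps$. For the initial data we also need a uniform bound.

\begin{lem}\label{mixed}
Let $q\in H^{l+2}(\Omega)$ satisfy $\p_z^2q+\mu\Delta q=f$, $q|_S=0$, $\p_zq|_B=0$. For small $\eps$, $\|q\|_{H^l}\lesssim\|f\|_{H^l}$. The constant and the threshold depend only on $l$ and $\|h\|_{C^{l+1}}$.
\end{lem}

\begin{proof}
Let $\cA=\|\p_zq\|_{H^l}+\eps\|q\|_{H^{l+1}}$ and $\cR=\|f\|_{H^l}+\eps\cA$. The equation gives $\|\p_z^2q\|_{H^{l-1}}\lesssim\cR$. Let $T=\nabla+\nabla h\,\p_z$ and $|\alpha|\le l$. Then $T^\alpha q$ vanishes on $S$. The difference $q'=\nabla^\alpha q-T^\alpha q$ is a combination of derivatives of $\p_zq$ of order less than $l$, with coefficients independent of $z$. So $\|\p_zq'\|+\eps\|\nabla q'\|\lesssim\cR$. Testing the equation for $\nabla^\alpha q$ against $T^\alpha q$ gives $\|\p_z\nabla^\alpha q\|+\eps\|\nabla\nabla^\alpha q\|\lesssim\cR$. Hence $\cA\lesssim\cR$, and so $\cA\lesssim\|f\|_{H^l}$. We conclude with $\|T^\alpha q\|\lesssim\|\p_zT^\alpha q\|$.
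\end{proof}

\section{Quasi-linearization}\label{quasi}

\subsection{The hierarchy of norms}
Consider a solution on $[0,T]$, $T<1$. For $1\le k\le N$ let
\[
\cN_k=\sum_{j+2l=k,\ j\ge1,\ 0\le l\le m}\|\eta_j\|_l+|n\cdot\eta_{k-1}|_S .
\]
In this section and the next we assume that
\begin{equation}\label{control}
\|\eta\|_{C^r([0,T]\times\overline{\Omega_0})}\le M,\qquad\text{each $\Omega_\tau$ is an $M$-lens},\qquad \cN_k(0)\le M\quad(k\le N).
\end{equation}
Let $\nu>0$ be small in terms of $M$, let $\eps_0\le\nu^3$, and set
\[
\kappa=\nu s,\qquad\gamma(k)=2N(k/N)^{5/4},\qquad\Lambda_k=\kappa^{-\gamma(k)} .
\]
Then $\eps\le\kappa^3$, $|\mu_i|\lesssim\kappa^{6-i}$ and $\frac12\le a\le2$. We make the bootstrap assumption
\begin{equation}\label{boot}
\cN_k\le\Lambda_k\qquad(1\le k\le N).
\end{equation}
Implicit constants depend on $M$, but not on $\nu$, $\eps_0$ or $T$. We write $o_k$ for any quantity bounded by $C\kappa^\beta\Lambda_k$, with $\beta>0$ a small absolute constant. For instance $\Lambda_{k-1}=o_k$ and $\Lambda_k\,o_k=o_k^2$.

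We call $k$ \emph{low} if $r\le k<N/25$, and \emph{high} if $N/25\le k\le N$. The function $\gamma$ is chosen to have the following properties:
\begin{align}
&\eps\Lambda_{k+1}=o_k&&\text{for }k<N,\label{gA}\\
&s^{-i}\Lambda_{k-i}=o_k&&\text{for $k$ high, }1\le i\le6,\label{gH}\\
&\kappa^{6-i}\Lambda_{k+4-i}=o_k&&\text{for $k$ low, }0\le i\le6,\label{gL}\\
&\kappa^{6-i}\Lambda_{k+3-i}\Lambda_{k+2}=o_k^2&&\text{for $k$ low, }1\le i\le6,\label{gLL}\\
&\Lambda_x\Lambda_{w+6}\le\Lambda_{x+w-42}&&\text{for }r\le w\le x.\label{gP}
\end{align}
Indeed, $\gamma'$ is positive and increasing, $\gamma'(N)=5/2$ and $\gamma'(N/25)=\sqrt5/2\in(1.1,1.15)$. This gives the first three. For \eqref{gLL}, let $c=\gamma'(k+2)\le1.15$. Since $\gamma'\ge0.99c$ on $[k-3,k+2]$, the power of $\kappa$ gained over $\Lambda_k^2$ is at least $6-i-(5.03-i)c>0$. Finally, by convexity, \eqref{gP} follows from $\frac54(1-\frac{42}w)\ge(1+\frac6w)^{5/4}$, which holds for $w\ge300$.

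\subsection{Products}
A \emph{factor} is a component of $\p^\alpha\eta_j$ with $j\ge1$, $|\alpha|\le m$, whose \emph{weight} $j+2|\alpha|$ is at least $2$. It is \emph{good} if it is a derivative of $Y_j$ or of $\p_zZ_j$, possibly of order zero. A \emph{product} is a product of factors, of weights $w_0\ge w_1\ge\cdots$, multiplied by a bounded coefficient. The functions $z$, $\eta_1$, $1/a$ and $\mu_i$ may enter the coefficient. The \emph{weight} and the \emph{level} of the product are
\[
w=w_0+\sum_{i\ge1}(w_i-2),\qquad \max(w_0,w-34).
\]
The level is at most the weight. The product is \emph{balanced} if $w-w_0\ge40$.

\begin{lem}\label{products}
Let $\Pi$ be a product of weight $w\le N+1$ and of level at most $\ell\le N$.
\begin{enumerate}
\item If $\Pi$ is balanced, $\|\Pi\|_{L^\infty}\lesssim\Lambda_{w-34}$. Otherwise $\Pi$ is a bounded multiple of its leading factor.
\item We have $\eps\|\Pi\|\lesssim\Lambda_\ell$. If all factors are good, $\|\Pi\|\lesssim\Lambda_\ell$. If $\ell\le N/2$, $\|\Pi\|\lesssim\Lambda_{\ell+2}$.
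\item If $r\le k\le N$ and $\ell\le\min(k,k+2-i)$, then $\|\mu_i\Pi\|=o_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Factors of weight at most $r$ are bounded, by \eqref{control}. This settles the unbalanced case. In a balanced product every factor has weight $w_i\le N-39$, so
\[
\|\p^\alpha\eta_j\|_{L^\infty}\lesssim\|\eta_j\|_{|\alpha|+3}\le\Lambda_{w_i+6}.
\]
Start from $\Lambda_{w_0+6}$, and apply \eqref{gP} for each other factor of weight greater than $r$. The final index is at most $w_0+6+(w-w_0-40)$. This proves 1. Statement 2 holds for a single factor by the definition of the norms, and so in general by 1. For $k$ low, 3 follows from the last bound of 2 and \eqref{gL}. For $k$ high, it follows from the first bound, \eqref{gH}, and $|\mu_i|/\eps\lesssim\kappa\,s^{-\max(i-2,0)}$.
\end{proof}

\subsection{The differentiated equations}

\begin{lem}\label{constraints}
Each of $\dive\eta_j$, $\curl Y_j$ and $c_j=\p_zY_j-\mu\nabla Z_j$ is a sum of terms
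\[
\mu_{i_1}\cdots\mu_{i_q}\,\p\eta_{b_1}\cdots\p\eta_{b_p},\qquad i_1+\dots+i_q+b_1+\dots+b_p=j,\quad p\geq1,\quad 1\le b_1,\dots,b_p<j .
\]
In $c_j$ every term has $q\ge1$. In the other two, the terms with $q=0$ contain only factors $\nabla Y_b$ and $\p_zZ_b$.
\end{lem}

\begin{proof}
For $j=1$ the three quantities vanish. Apply $D$, using
\[
D\p\eta_b=\p\eta_{b+1}-(\p Y_1\cdot\nabla)\eta_b-\p Z_1\,\p_z\eta_b .
\]
For the entry $\p_zY_b$, each quadratic term contains a factor $\p_zY_{b'}$. For the entries $\nabla Y_b$ and $\p_zZ_b$, a factor $\nabla Z$ appears only next to a factor $\p_zY_{b'}$. In all cases $b'\le j$. We substitute $\p_zY_{b'}=\mu\nabla Z_{b'}+c_{b'}$ and conclude by induction.
\end{proof}

\begin{prop}\label{linearized}
Let $r<k\le N$, and put $\Xi=\Xi_{k-1}$, $V=\cL\Xi$, $\sigma=n\cdot\Xi$. Then
\begin{equation}\label{XiV}
\|\Xi\|_0\lesssim\Lambda_{k-1},\qquad\|V-\eta_k\|_0+\|\Xi_k-\eta_k\|_0=o_k,
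\end{equation}
and there is a function $\pi$ such that
\begin{equation}\label{wave}
(DV)^\flat-\frac{6k}s\mu V^3dz+d\pi=F+\sum_{i=1}^6\mu_i\Pi_i\ \text{ in }\Omega_\tau,\qquad \pi=a\sigma+G\ \text{ on }S.
\end{equation}
The coefficients of $\Pi_i$ are sums of products of level at most $\min(k-1,k+1-i)$, and
\begin{equation}\label{FG}
\|F\|_0'\lesssim\cN_k+o_k,\qquad|G|_S+|\sigma-n\cdot\eta_{k-1}|_S=o_k,\qquad|DG|_S\lesssim\cN_k+|Y_{k-1}|_S+o_k .
\end{equation}
If $k$ is high, then $\dist(\Xi_k)=o_k$.
\end{prop}

\begin{proof}
\emph{The brackets.} Let $k\ge p\ge q\ge q'$, with $k\le p+q+q'\le k+1$. We claim that
\[
\|[\eta_p,\eta_q,\eta_{q'}]\|_0\lesssim\|\eta_p\|_0+o_k .
\]
Balanced terms are $o_k$. The others are bounded multiples of components of $\eta_p$, so only the occurrences of $Z_p$ in the horizontal part need attention. Each of them comes with a factor $\p_zY_b$, $1\le b\le q$. By Lemma~\ref{constraints} this supplies some $\mu_i$ with $i<q$. Since $p\le k-i$, Lemma~\ref{products}(3) proves the claim.

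The claim gives \eqref{XiV}, using $k-1$ in place of $k$ for the first bound. As $\p_zY_1=O(\mu)$, we have $\|(\xi\cdot\p)\eta_1\|_0\lesssim\|\xi\|_0$ for every $\xi$. Since $DV=\cL^2\Xi+(V\cdot\p)\eta_1$, the claim also gives
\begin{equation}\label{DV}
\|DV-\eta_{k+1}\|_0\lesssim\cN_k+o_k.
\end{equation}

\emph{The interior equation.} Take $j=k-1$ in \eqref{mom}, and set
\[
\pi=P_j+\sum_{b>j/2}\binom jb\ba_{j-b}\cdot\eta_b .
\]
Then
\[
\ba_j\cdot d\eta_0+d\pi=-\sum_{1\le b\le j/2}\binom jb\ba_{j-b}\cdot d\eta_b+\sum_{b>j/2}\binom jb\eta_b\cdot d\ba_{j-b}.
\]
By \eqref{aj}, the form $\eta_{k+1}^\flat+k\mu'Z_k\,dz+d\pi$ is therefore a sum of terms
\[
Y_p\cdot dY_q\quad(p+q=k+1,\ q\geq1),\qquad\mu_iZ_p\,dZ_q\quad(p+q+i=k+1).
\]
Here $q\le k/2+2$ and $p\le k$, and $p\le k-1$ when $i\ge1$.

The horizontal part of $Y_p\cdot dY_q$ has good factors, and we put it in $F$. We expand its vertical part by Lemma~\ref{constraints}. This gives terms $\mu_i\Pi$ with $i<q$, where $\Pi$ has level at most $k-i$. All terms carrying $\mu_0$ also go into $F$: we have $\|\mu\Pi\|_0'\le\eps\|\Pi\|$, and the only products of level $k$ are bounded multiples of $\eta_k$. The remaining terms have the form $\mu_i\Pi_i$ with the stated level. Finally we replace $\eta_{k+1}$ by $DV$, using \eqref{DV}, and $Z_k$ by $V^3$. The difference $V^3-Z_k$ has level at most $k-1$ and contributes to $\Pi_1$.

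Before this last replacement, the same identity with $k-1$ in place of $k$ shows that
\[
\dist(\eta_k)\lesssim\Lambda_{k-1}+\sum_{i=1}^6s^{-i}\Lambda_{k-i}.
\]
For $k$ high this is $o_k$, by \eqref{gH}. So $\dist(\Xi_k)=o_k$.

\emph{The boundary condition.} Since $P_j=0$ and $\ba=an$ on $S$,
\[
G=\sum_{j/2<b<j}\binom jb\ba_{j-b}\cdot\eta_b-\ba\cdot(\Xi-\eta_{k-1}).
\]
Up to balanced products, which are $o_k$ in $L^\infty$, both $G$ and $\sigma-n\cdot\eta_{k-1}$ are sums of bounded multiples of $\eta_b$ with $b\le k-2$. The same holds for $DG$ with $b\le k-1$. Now $|\eta_b|_S\lesssim|n\cdot\eta_b|_S+|Y_b|_S$. For $b\le k-2$, \eqref{trace} bounds this by $\Lambda_{b+1}+(\Lambda_b\Lambda_{b+2})^{1/2}=o_k$. This proves \eqref{FG}.
\end{proof}

\section{The energy}\label{energy}

With the notation of Proposition~\ref{linearized}, define for $r<k\le N$
\[
E_k=\|V\|_0^2+\int_S\frac{\pi^2}a\,dy .
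\]

\begin{prop}\label{coercive}
Under \eqref{control} and \eqref{boot}, we have $E_k^{1/2}\lesssim\cN_k+o_k$ and $\cN_k\lesssim E_k^{1/2}+o_k$.
\end{prop}

\begin{proof}
By Proposition~\ref{linearized}, $E_k^{1/2}$ is comparable to $\|\eta_k\|_0+|n\cdot\eta_{k-1}|_S$, up to $o_k$. By induction on $l$, it is thus enough to show that
\begin{equation}\label{step}
\|\eta_j\|_l\lesssim\|Y_{j+2}\|_{H^{l-1}}+o_k\qquad(j+2l=k,\ j\geq1,\ 1\le l\le m).
\end{equation}
We apply Proposition~\ref{divcurl} to $\eta_j$. Its last term is at most $\Lambda_{k-2}$.

\emph{Interior terms.} Take up to $l-1$ derivatives of a term of Lemma~\ref{constraints}. The resulting products have level at most $k-1$, and weight at most $k-i$ if they come with a factor $\mu_i$. By Lemma~\ref{products}, $\dive\eta_j$ and $\curl Y_j$ are $o_k$ in $H^{l-1}$. For $c_j$ we use one of the two norms, according to the range of $k$:
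\begin{align*}
\eps^{-1}\|c_j\|_{H^{l-1}}&\lesssim\sum_{i=0}^6s^{-i}\Lambda_{k-\max(i,1)}=o_k&&\text{for $k$ high},\\
\|c_j\|_{H^l}&\lesssim\sum_{i=0}^6\kappa^{6-i}\Lambda_{k+4-i}=o_k&&\text{for $k$ low}.
\end{align*}

\emph{Boundary term.} Call a term \emph{negligible} if it is a product of good factors of level at most $k-1$, or is of the form $\mu_i\Pi$ with $\Pi$ of weight at most $\min(k,k+2-i)$. Negligible terms are $o_k$ in $L^2$. The margin $2$ accounts for the terms of \eqref{aj} in which $Z_{j+2-i}$ is $Z_1$ or $z$, and so counts as a coefficient.

For $l=1$, let $q=P_j+\ba\cdot\eta_j$. Its trace on $S$ is $a\,n\cdot\eta_j$, and \eqref{mom} gives
\[
dq=\eta_j\cdot d\ba-\sum_{b=1}^j\binom jb\ba_b\cdot d\eta_{j-b}.
\]
All terms on the right except $Y_{j+2}\cdot dy$ are negligible. Also $|q|_S\lesssim\Lambda_{k-1}$. Hence $|\cB_1\eta_j|_{1/2}\lesssim\|Y_{j+2}\|+o_k$.

For $l\ge2$, let $\zeta=-Y_2/a$, which equals $\nabla h$ on $S$, and let $T=\nabla+\zeta\p_z$. Evaluating \eqref{mom} on the tangent fields $T$, we get on $S$
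\[
TZ_j-\zeta\cdot TY_j=-\frac1a\sum_{b=1}^j\binom jb\ba_b\cdot T\eta_{j-b}.
\]
Apply $l-2$ more fields $T$. On the left, the terms in which all derivatives fall on $\eta_j$ form $\cB_l\eta_j$. The other terms, on both sides, are defined in $\Omega_\tau$. They and their first derivatives are products of weight at most $k$, and we examine them.

Those that contain some $a_b$ with $b\ge1$, or a derivative of $a$, are negligible by \eqref{aj}. The rest contain only derivatives of the $Y_b$ and of $Z_j$. The function $Z_j$ occurs only when a derivative has fallen on the coefficient $\zeta$ of some $T$, and then it carries a $\p_z$. So all these factors are good. The only one of weight $k$ is $\p^{l-1}Y_{j+2}$. Therefore $|\cB_l\eta_j|_{1/2}\lesssim\|Y_{j+2}\|_{H^{l-1}}+o_k$, and \eqref{step} follows.
\end{proof}

\begin{prop}\label{apriori}
For every $M$ there are $\nu>0$ and $M'$ with the following property. Let $\eps_0\le\nu^3$ and $T<1$. If a solution on $[0,T]$ satisfies \eqref{control} and its norms $\cN_k$ are continuous, then \eqref{boot} holds on $[0,T]$, and
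\[
\|\eta\|_{C^{r+1}([0,T]\times\overline{\Omega_0})}\le M'.
\]
\end{prop}

\begin{proof}
For small $\nu$, \eqref{boot} holds strictly at $\tau=0$. We show that \eqref{boot} implies $\cN_k=o_k$ for all $k$. Since $\kappa\le\nu$, this improves \eqref{boot} when $\nu$ is small, and the first assertion follows by continuity. For $k\le r$ we have $\cN_k\lesssim1$ by \eqref{control}. So let $k>r$.

\emph{The energy identity.} The field $V$ belongs to $\cH$, and its flux through $S$ is $D\sigma+\sigma\dive(Y_1|_S)$. Pair \eqref{wave} with $V$, and use
\[
\int(DV)^\flat(V)=\frac12\frac d{d\tau}\|V\|_0^2+\frac3s\mu\|V^3\|^2,\qquad\sigma=\frac{\pi-G}a .
\]
With \eqref{FG} and Proposition~\ref{coercive}, we find
\begin{equation}\label{Eid}
E_k'\le\frac{12k-6}s\mu\|V^3\|^2+2\sum_{i=1}^6\int\mu_i\Pi_i(V)+C\big(E_k+|Y_{k-1}|_S^2\big)+o_k^2 .
\end{equation}

For $k=N$ this needs a justification. In Lagrangian coordinates, \eqref{wave} tested against fixed elements of $\cV$ is a second order equation for $\Xi\in L^\infty(\cV)\cap W^{1,\infty}(\cH)$. Its mass and stiffness forms are symmetric and Lipschitz in time, and its source lies in $L^2(\cH')+H^1(\cV')$. The energy identity is obtained by mollifying in time, as in \cite[Ch.~3, \S8]{LM}; the commutators with the two forms tend to zero by Friedrichs' lemma.

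Apply \eqref{timetrace} to $f=Y_{k-2}$, with $\Theta$ a large multiple of $(Y_2,z)$. This is allowed because $n\cdot(Y_2,z)=h+a|\nabla h|^2$. We get
\begin{equation}\label{J}
C|Y_{k-1}|_S^2\le J'+C'E_k+o_k^2,\qquad|J|\lesssim\Lambda_{k-1}\Lambda_k=o_k^2 .
\end{equation}
It remains to bound the first two terms of \eqref{Eid}.

\emph{Low orders.} The components of $V$ have level at most $k$. By the last bound of Lemma~\ref{products}(2), both terms are bounded by $C\sum_{i=1}^6\kappa^{6-i}\Lambda_{k+3-i}\Lambda_{k+2}$. This is $o_k^2$, by \eqref{gLL}.

\emph{High orders.} By \eqref{gH},
\begin{equation}\label{Pihigh}
\|\mu_i\Pi_i\|_0'\lesssim s^{-i}\Lambda_{\min(k-1,k+1-i)}=s^{-1}o_k,
\end{equation}
so the second term is $s^{-1}o_k^2$. If $k<N$, then \eqref{FG} at order $k+1$ gives $|n\cdot\Xi_k|_S\lesssim\Lambda_{k+1}$. We apply \eqref{v2} to $\Xi_k$ and use \eqref{XiV} and \eqref{gA}:
\[
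\eps\|V^3\|\lesssim\eps\Lambda_{k+1}+o_k=o_k .
\]

Thus for every $r<k<N$, the quantity $\tilde E=E_k-J=E_k+o_k^2$ satisfies $\tilde E'\le C\tilde E+s^{-1}o_k^2$. For $\beta<\gamma(k)$ we have $\int_0^\tau s^{-1}\kappa^{2\beta-2\gamma(k)}\lesssim\kappa(\tau)^{2\beta-2\gamma(k)}$. So Gronwall's lemma gives $E_k=o_k^2$.

\emph{The top order.} For $k=N$ we use \eqref{v1} instead. For small $\nu$ it gives
\[
(12N-6)\,\mu\|V^3\|^2\le6N\|V\|_0^2+o_N^2 .
\]
On average the kinetic energy $\|V\|_0^2$ is only half of $E_N$. To exploit this, let $I=\int V^\flat(\Xi)$. By \eqref{XiV} and \eqref{gH}, $s^{-1}|I|\lesssim s^{-1}\Lambda_{N-1}\Lambda_N=o_N^2$. Pairing \eqref{wave} with $\Xi$, and using \eqref{Pihigh} and $D\Xi=V+(\Xi\cdot\p)\eta_1$, we obtain
\[
I'=\|V\|_0^2-\int_S\pi\sigma\,dy+O(s^{-1}\Lambda_{N-1}\Lambda_N)=2\|V\|_0^2-E_N+o_N^2 .
\]
Hence $\tilde E=E_N-J-3Ns^{-1}I=E_N+o_N^2$ satisfies
\[
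\tilde E'\le\Big(\frac{3N}s+C\Big)\tilde E+s^{-1}o_N^2 .
\]
The homogeneous solution grows like $s^{-3N}$, whereas $\Lambda_N^2=(\nu s)^{-4N}$. Integration gives $E_N=o_N^2$. By Proposition~\ref{coercive}, $\cN_k=o_k$ for all $k$, as claimed.

\emph{The flow.} For $j\geq1$ and $j+|\alpha|\le r+2$ we now have $|\p^\alpha\eta_j|\lesssim\Lambda_{2r+10}\le(\nu s)^{-1/2}$, because $\gamma(610)<1/2$. Let $\Phi$ be the collection of derivatives of $\eta$ of order $r+1$ in time and space. The chain rule applied to $\p_\tau^j\eta=\eta_j\circ\eta$, together with \eqref{control}, gives $|\p_\tau\Phi|\lesssim|\Phi|+(\nu s)^{-1/2}$. Since $\Phi(0)$ is bounded and $s^{-1/2}$ is integrable on $[0,1]$, $\Phi$ is bounded in terms of $M$.
\end{proof}

\section{Construction of the solutions}\label{construction}

\subsection{Time derivatives at the initial time}

\begin{lem}\label{jets}
Let $K$ be large enough. For data as in Theorem~\ref{main} with $\delta$ small, the differentiated equations determine $\eta_1,\dots,\eta_N$ at $\tau=0$. These fields are bounded in $H^m(\Omega_0)$ uniformly in the data. As $\delta\to0$, they converge in $C^r$ to the corresponding derivatives of $\eta_*$.
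\end{lem}

\begin{proof}
In the variables $(y,z)$, the potential solves $\p_z^2\phi+\mu\Delta\phi=0$, and we have $Y_1=\nabla\phi-y$, $Z_1=-\int_0^z\dive Y_1$. Next, \eqref{mom} and $\dive\Xi_{j+2}=0$ read
\[
(Y_{j+2},\mu Z_{j+2})=-\p P_j+(F^h,F^3),\qquad\dive\eta_{j+2}=f,
\]
where $F^h,F^3,f$ are polynomials in $\eps_0$, in $\eta_0,\dots,\eta_{j+1}$ and in their first derivatives. With the condition $Z_{j+2}|_B=0$, this is equivalent to
\begin{gather*}
\p_z^2P_j+\mu\Delta P_j=\p_zF^3+\mu(\dive F^h-f),\qquad P_j|_S=0,\qquad\p_zP_j|_B=F^3,\\
Y_{j+2}=F^h-\nabla P_j,\qquad Z_{j+2}=\int_0^z(f-\dive Y_{j+2})\,dz .
\end{gather*}
No division by $\mu$ occurs. Boundary data $f_S$, $f_B$ are removed by subtracting $f_S(y)+(z-\rho)f_B(y)$. Then Theorem~\ref{edge} and Lemma~\ref{mixed} bound $\phi$ and each $P_j$ uniformly, with the loss of a fixed number of derivatives at each step. This gives the bounds if $K$ is a large multiple of $N$. Any limit point as $\delta\to0$ satisfies the same recursion with $\eps_0=0$. That recursion has a unique solution, and the derivatives of $\eta_*$ satisfy it.
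\end{proof}

\subsection{Local existence}
Here $\eps_0$ is fixed and constants may depend on it. We return to the time $t$ and work on the fixed domain $\Omega_0$, with faces $S$ and $B$. Let $X(t,\cdot)$ be the physical position of the particles, $X_j=\p_t^jX$ and $\bbm=X_2+ge_3$. Since
\begin{equation}\label{kelvin}
\bbm\cdot dX=\p_t(X_1\cdot dX)+d\big(gX^3-\tfrac12|X_1|^2\big),
\end{equation}
the equations are equivalent to
\begin{equation}\label{lag}
\p_t\det\p X=0,\qquad d(X_1\cdot dX)=0,\qquad\bbm\cdot dX=0\text{ on }TS,\qquad X^3=0\text{ on }B.
\end{equation}

Define $\Xi_j$ by \eqref{Xi}, with the $X_j$ in place of the $\eta_j$, so that $\dive\Xi_j=\p_t^j\det\p X$. Let $\cC\xi=\frac12[\xi,X,X]$. The flux of $\cC\xi$ through $S$ is $n_X\cdot\xi$, where $n_X$ is normal to $X(S)$. All fields $\xi$ below have $\xi^3=0$ on $B$. Let $\cX^l$ be the space of those with $\p_t^j\xi\in L^\infty(H^{l'})$ whenever $j+2l'\le2l$. The Sobolev conditions of Definition~\ref{class} say that $X_j\in\cX^m$ for $j\le24$.

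For $1\le l\le m$ consider the operator
\[
\cT(\xi,\lambda)=\big(d(\xi\cdot dX),\ \dive\cC\xi+\lambda,\ \bbm\cdot\xi|_S\big),
\]
from $H^l\times\R$ to $\{\text{closed two-forms in }H^{l-1}\}\times H^{l-1}\times H^{l-1/2}(S)$. It involves only first derivatives of $X$, and depends continuously on $X,X_2\in H^m$.

We say that values $X_0,\dots,X_N$ given at a time $t_0$ are \emph{admissible} if:
\begin{enumerate}
\item[(i)] up to order $N-1$, they are the derivatives at $t_0$ of some map with $X_j\in\cX^m$ for $j\le24$; $X_0$ is an embedding; and $\bbm\cdot n_X>0$;
\item[(ii)] $\Xi_j\in\cV$ for $1\le j<N$ and $\Xi_N\in\cH$; $X_1\cdot dX$ is closed; and for $j\le N-2$, $\p_t^j(\bbm\cdot dX)$ is the differential of an $H^1$ function vanishing on $S$;
\item[(iii)] $\cT$ is an isomorphism for $1\le l\le m$.
\end{enumerate}

\begin{prop}\label{local}
Admissible values at $t_0$ are attained by a unique solution on a neighborhood of $t_0$. All the quantities in Definition~\ref{class} are continuous in time, in the corresponding norms.
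\end{prop}

\begin{proof}
\emph{The scheme.} Let $X$ be any map. Expand $\p_t^{23}(X_1\cdot dX)$, and move $d$ onto the factor with the lower index. This gives
\[
\p_t^{23}(X_1\cdot dX)=X_{24}\cdot dX+R+dq,\qquad q=\sum_{b=1}^{11}\binom{23}{b-1}X_b\cdot X_{24-b},
\]
where $R$ is a combination of the forms $X_{24-b}\cdot dX_b$, $1\le b\le12$. By \eqref{kelvin},
\begin{equation}\label{24}
\p_t^{24}(\bbm\cdot dX)=\p_t^2(X_{24}\cdot dX+R)+d(\bbm\cdot X_{24}+G),
\end{equation}
where $G$ is a combination of the $X_{26-b}\cdot X_b$, $3\le b\le13$. Write also $\Xi_{24}=\cC X_{24}+R'$. The terms $R$, $R'$ and $G$ involve only $X_0,\dots,X_{23}$.

For a map that is not a solution, $\bbm$ need not be normal to the surface. Write $\bbm=b\,n_X+\be$ on $S$, with $\be\perp n_X$, and extend $\be$ to $\R^3$ by a fixed linear operator from $H^{5/2}(S)$ to $H^3$. Let $\mathsf T_\be\xi$ be Bony's paraproduct \cite{Bo} of $\be$ with the Stein extension of $\xi$, summed over components. The standard estimates give
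\begin{equation}\label{para}
\|\mathsf T_\be\xi\|_{H^l}\lesssim\|\be\|_{H^3}\|\xi\|_{H^l},\qquad\|\be\cdot\xi-\mathsf T_\be\xi\|_{H^1}\lesssim\|\be\|_{H^3}\|\xi\|_{L^2}.
\end{equation}

Consider the ball of radius $A$ in $\cX^m$, on $|t-t_0|\le T$, restricted to the fields $\xi_\circ$ with $\p_t^j\xi_\circ(t_0)=X_{24+j}$ for $j<2m$. By (i) it is not empty for large $A$. Given $\xi_\circ$, define $X$ by $\p_t^{24}X=\xi_\circ$ and the given values at $t_0$. We look for $\xi$, with the same values at $t_0$, such that
\begin{equation}\label{linear}
\begin{gathered}
\Xi:=\cC\xi+R'\in\cV,\qquad\p_t^2(\xi\cdot dX+R)+d\pi=0,\\
\pi=\bbm\cdot\xi-\mathsf T_\be\xi+G\quad\text{on }S.
\end{gathered}
\end{equation}
Below, $C_0$ denotes constants independent of $A$, and $T$ is small in terms of $A$. Integration in time gives $\|X_j\|_{\cX^m}\le C_0$ for $j\le23$. In particular $\|X_j\|_{H^5}\le C_0$ for $j\le N-11$. So $\p X$, $b$, $\be$, and the factors of lower index in $R$ and $R'$, are bounded together with $2m+1$ time derivatives. The same holds with $2m$ derivatives for the factors of lower index in $G$.

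\emph{Time regularity.} Divergence free fields with zero flux annihilate exactly the exact forms, and every mean zero function in $L^2(S)$ is the flux of an element of $\cV$. Hence $\cV$ is dense in $\cH$, and \eqref{linear} is equivalent to
\[
\frac{d^2}{dt^2}\int(\xi\cdot dX+R)(\chi)+\int\chi\cdot\p(\be\cdot\xi-\mathsf T_\be\xi)+\int_S\big(b\,n\cdot\Xi+G-b\,n\cdot R'\big)\,n\cdot\chi\,dy=0
\]
for all $\chi\in\cV$, where $\xi=\cC^{-1}(\Xi-R')$. This is a second order equation for $\Xi$. Its mass matrix is $\p X^T\p X/\det\p X$, its stiffness coefficient is $b>0$, and by \eqref{para} the middle term is bounded on $\cH\times\cH$.

By (ii) and \eqref{24}, the prescribed values satisfy this equation and its first $2m-2$ time derivatives at $t_0$; note that $\be$ vanishes to that order. Use Galerkin spaces that contain the prescribed $\p_t^j\Xi(t_0)$, $j<2m$. The approximate solutions then have these derivatives at $t_0$, and their derivative of order $2m$ is a projection of the prescribed one.

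Differentiate the equation up to $2m-1$ times and apply the energy estimate, integrating the boundary terms by parts in time. The only sources not bounded by $C_0$ are $\p_t^{2m+1}(R,R')$ in $L^1(L^2)$ and $\p_t^{2m}(G-b\,n\cdot R')$ in $L^1(L^2(S))$. They contain $\p_t^{2m}\xi_\circ$ and $\p_t^{2m-1}\xi_\circ$ respectively. By \eqref{timetrace} on the fixed domain, both norms are at most $C_0T^{1/2}A\le1$. We obtain a unique solution, with $\p_t^j\Xi$ bounded by $C_0$ in $\cV$ for $j<2m$, and in $\cH$ for $j=2m$. These derivatives are continuous in time, by the energy identity.

\emph{Space regularity.} The two-form $d(\xi\cdot dX+R)$ is affine in $t$, and vanishes with its derivative at $t_0$. So
\begin{equation}\label{ell}
d(\xi\cdot dX)=-dR,\qquad\dive\cC\xi=-\dive R',\qquad\bbm\cdot\xi-\mathsf T_\be\xi=\pi-G\text{ on }S.
\end{equation}
For small $T$, the operator on the left, completed by $\lambda$, is close to $\cT(t_0)$. It is thus an isomorphism for $1\le l\le m$. For $l=1$, the same is true if the boundary operator is replaced by $b\,n_X\cdot\xi$.

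We prove $\|\p_t^j\xi\|_{H^l}\le C_0$ for $j+2l\le2m$, by induction on $l$ and then on $j$. The case $l=0$ is known. By the induction hypothesis, $\p_t^{j+2}(\xi\cdot dX+R)$ is bounded in $H^{l-1}$. As $\p_t^j\pi$ is bounded in $L^2(S)$, it is bounded in $H^l$. Differentiate \eqref{ell} $j$ times. All terms other than those containing $\p_t^j\xi$ are bounded by $C_0$ in the target space of order $l$. For $l\ge2$ we conclude from the isomorphisms of orders $l$ and $1$.

For $l=1$, we move $\be\cdot\xi-\mathsf T_\be\xi$ to the right-hand side by \eqref{para}. The second isomorphism provides an $H^1$ field with the same curl, divergence and flux as $\p_t^j\xi$; here $\lambda=0$ by the divergence theorem. The two fields coincide, since $\Omega_0$ is simply connected. The same induction gives continuity in time. Thus $\|\xi\|_{\cX^m}\le C_0$, and the ball is preserved if $A\geq C_0$.

\emph{Contraction.} Take two inputs, with outputs $\xi$ and $\tilde\xi$, and denote differences by $\delta$. Then $\delta\xi$ solves \eqref{linear} with zero initial values, and with $R$, $R'$, $G$ replaced by
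\[
\delta R+\tilde\xi\cdot d\,\delta X,\qquad\delta R'+(\delta\cC)\tilde\xi,\qquad\delta G+\delta\bbm\cdot\tilde\xi-\mathsf T_{\delta\be}\tilde\xi .
\]
Apply the preceding estimates with $m-1$ in place of $m$. The derivatives of $\tilde\xi$ that occur are controlled by its $\cX^m$ norm. Every term contains a difference of some $X_j$ with $j\le23$. Hence $\|\delta\xi\|_{\cX^{m-1}}\le C(A)T^{1/2}\|\delta\xi_\circ\|_{\cX^{m-1}}$. The ball is complete for this norm, so there is a unique fixed point.

\emph{The fixed point is a solution.} It has $\xi=X_{24}$. By \eqref{ell}, $\p_t^{24}\det\p X=0$ and $\p_t^{23}d(X_1\cdot dX)=0$. With (ii), this gives the first two equations of \eqref{lag}. Let $\omega$ be the restriction of $\bbm\cdot dX$ to $TS$. By \eqref{24} and \eqref{linear}, $\p_t^{24}\omega=d(\mathsf T_\be\xi)$ on $TS$. So
\[
\|\p_t^{24}\omega\|_{H^{5/2}(S)}\lesssim\|\be\|_{H^3}\lesssim\|\omega\|_{H^{5/2}(S)}.
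\]
Since $\omega$ vanishes at $t_0$ with its first $23$ derivatives, $\omega=0$. Conversely, every solution has $\be=0$, and is a fixed point for large $A$ and small $T$. This proves uniqueness.
\end{proof}

\begin{lem}\label{iso}
For small $\eps_0$, condition (iii) holds at $t=0$, and along every solution that satisfies \eqref{control}.
\end{lem}

\begin{proof}
Along a solution $\bbm$ is normal. If $\cT(\xi,\lambda)=0$, then $\lambda=0$ by the divergence theorem, and $\xi$ is a harmonic gradient tangent to the boundary. So $\cT$ is injective.

Write $\xi=(u,\eps w)$ in the variables \eqref{change}. Since $\zeta\in H^m$, the tensor $\cB_l(u,w)$ differs from $T^{l-1}(w-\zeta\cdot u)$ by terms bounded in $H^1$ by $C\|\xi\|_{H^{l-1}}$. So Proposition~\ref{divcurl} gives
\[
\|\xi\|_{H^l}\lesssim\|\cT(\xi,\lambda)\|+\|\xi\|_{H^{l-1}}+|\lambda|.
\]
By compactness and injectivity, $\cT$ is bounded below.

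At $t=0$ the faces are smooth, and $\cT$ is onto. Indeed, on a contractible Lipschitz domain, a closed two-form in $H^{l-1}$ has a primitive in $H^l$ \cite{CM}. The divergence and the fluxes are then adjusted by solving a Neumann problem, with $\lambda$ chosen for compatibility, and Theorem~\ref{edge} gives the regularity. Since $\cT$ depends continuously on $t$, the method of continuity shows that it remains onto.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Choose $\delta_0>0$ and $M$ such that, for data close to the reference profile, any solution with
\begin{equation}\label{close}
\|\eta-\eta_*\|_{C^r([0,T]\times\overline{\Omega_0})}\le\delta_0
\end{equation}
consists of uniformly bi-Lipschitz maps and satisfies \eqref{control}. This is possible by Lemma~\ref{jets}, because $\eta_*$ is a compact family of embeddings onto lenses.

Take a sequence of data with $\eps_0\to0$ and profiles tending to $(\rho_*,\varphi_*)$ in $C^K$. By Lemmas~\ref{jets} and~\ref{iso} their initial values are admissible; for (i) one uses the Taylor polynomial. Let $\eta^n$ be the solutions given by Proposition~\ref{local}. Let $T_n\in(0,1]$ be the supremum of the times $T<1$ such that $\eta^n$ exists on $[0,T]$, with continuous norms, and satisfies \eqref{close}. By Proposition~\ref{apriori}, $\eta^n$ is bounded in $C^{r+1}$ on $[0,T_n)$, uniformly in $n$. It therefore extends to $T_n$ in $C^r$. We claim that
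\begin{equation}\label{conv}
\|\eta^n-\eta_*\|_{C^r([0,T_n]\times\overline{\Omega_0})}\to0 .
\end{equation}
Passing to a subsequence, suppose that $T_n\to T_\infty$. If $T_\infty=0$, the claim follows from Lemma~\ref{jets} and the $C^{r+1}$ bound. Otherwise, for $T<T_\infty$, the sequence is compact in $C^r$ on $[0,T]$. Every limit solves \eqref{kin}, \eqref{dyn} with $\eps_0=0$, and equals $\eta_*$ by uniqueness for \eqref{SV}. The $C^{r+1}$ bound takes care of the remaining interval $[T,T_n]$, and \eqref{conv} follows.

Suppose that $T_n<1$ for some large $n$. By \eqref{boot}, the norms $\cN_k$ stay bounded up to $T_n$. So does $\|\eta^n\|_{H^m}$, by Gronwall's lemma applied to $\p_\tau\eta=\eta_1\circ\eta$. Hence $\eta^n$ is a solution on $[0,T_n]$. Its derivatives have weak limits at $T_n$; for the one of order $N$ this follows from \eqref{wave}. These limits are admissible: (i) is obtained by a higher order reflection in time, (ii) by passing to the limit, and (iii) from Lemma~\ref{iso}. Proposition~\ref{local} continues the solution beyond $T_n$, and by \eqref{conv} the bound \eqref{close} persists for a while. This contradicts the definition of $T_n$.

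So $T_n=1$ for large $n$. Since the sequence of data was arbitrary, this proves global existence for some $\delta>0$, together with items 1 and 3. Uniqueness follows from Proposition~\ref{local}, which applies at every time along the solution.

For item 2, the tangent of the contact angle is $\eps|\nabla h|$. The Taylor coefficient is $ga(1+\eps^2|\nabla h|^2)^{1/2}$, and $a-1=O(\eps_0^2s^4)$ by \eqref{aj}. The velocity is $v=(y+sY_1,\ \eps(sZ_1-2z))$. Its physical gradient is $O(s)$, because $\nabla_x=s\nabla$, $\p_{x_3}=(s/\eps)\p_z$ and $\p_zY_1=\mu\nabla Z_1$. \qed

\end{document}
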